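\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{question}[prop]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Na}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}

\title{On Pythagoras numbers of real function fields: $2n$ squares suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every sum of squares in a field of transcendence degree $n\geq 1$ over $\R$ is a sum of $2n$ squares. Thus $2n$ squares of rational functions suffice in Hilbert's 17th problem for every nonnegative polynomial in $n$ variables, whatever its degree and its zeros. This replaces Pfister's bound $2^n$ from 1967. The new bound is sharp up to an additive term $O(\log n)$. The main tool is a Positivstellensatz for the simplex with two squares per facet.
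\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the number of squares needed to represent a nonnegative rational function.

\begin{dfn}
Let $A$ be a commutative ring. The Pythagoras number $p_{2s}(A)$ is the least $\ell\le\infty$ such that $\ell$ summands suffice for every sum of $2s$-th powers in $A$. The level of a field that is not formally real is the least number of squares with sum $-1$.
\end{dfn}

For real polynomial rings these numbers are now known. Choi, Dai, Lam and Reznick \cite{cldr} proved $p_2(\R[x_1,\dots,x_n])=\infty$ for $n\geq2$. Kowalczyk and Vill \cite{kv} extended this to all even exponents, and Kowalczyk \cite{ko} settled the univariate case. The only finite value is $p_2(\R[x])=2$.

With denominators the numbers become finite, and the problem is to find their size. By Artin \cite{artin}, a nonnegative polynomial is a sum of squares of rational functions. Pfister \cite{pf67} showed that $p_2(K)\le 2^n$ if $K$ has transcendence degree $n$ over $\R$, and then all $p_{2s}(K)$ are finite by Becker \cite{becker}. Combined with the results of Cassels \cite{cassels} and of Cassels, Ellison and Pfister \cite{cep}, this gives
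\[
n+2\le p_2(\R(x_1,\dots,x_n))\le 2^n\qquad(n\geq2).
\]
Pfister asked for the true value \cite[\S4, Problem 1]{pf71}. The upper bound has been lowered for polynomials of small degree by Benoist \cite{benoist} and by Benoist and Wittenberg \cite{bw}. We know of no improvement in the literature that is valid in all degrees.

Our main result is the following.

\begin{thm}\label{thm:main}
If $K$ is a field of transcendence degree $n\geq1$ over $\R$, then $p_2(K)\le 2n$.
\end{thm}

A short parity argument shows that the constant $2$ cannot be lowered.

\begin{cor}\label{cor:asymptotic}
For $n\geq2$ we have $2n+2-2\lceil\log_2n\rceil\le p_2(\R(x_1,\dots,x_n))\le 2n$.
\end{cor}

The proof of Theorem \ref{thm:main} has two parts. First, we show that a polynomial which is positive on a simplex with barycentric coordinates $a_1,\dots,a_r$ has the form $\sum a_j(f_j^2+g_j^2)$ with rational functions $f_j,g_j$. Consequently, the quadratic form $\langle a_1,a_1,\dots,a_r,a_r\rangle$ is isotropic over the function field of any variety that misses the simplex. This makes the existence of a representation follow from an open condition.

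Second, we take a vector $g\in K^{2n}$ and put $a_j=g_{2j-1}^2+g_{2j}^2$. We apply to $g$ an orthogonal matrix of rational functions of large degree. This preserves $\sum a_j$ but makes $g$ exponentially large at nonreal points, whereas general position costs only a power of the degree. On the relevant set of nonreal points, $[a_1:\dots:a_n]$ is thereby pushed off the simplex.

Section \ref{sec:curves} contains a Fej\'er--Riesz theorem for families of curves. It is used in Section \ref{sec:simplex} to prove the result on the simplex. In Section \ref{sec:fields} we prove the two statements above and deduce bounds for levels and higher Pythagoras numbers. The last section lists open problems.

\begin{rem}
We do not prove here that $2n$ is attained for $n\geq3$. Also, the proof of Theorem \ref{thm:main} uses Weierstrass approximation, so unlike Pfister's it does not apply over arbitrary real closed fields.
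\end{rem}

\section{Sums of two squares on curves}\label{sec:curves}

For an $\R$-algebra $A$ we write $A[i]=A\otimes_\R\C$ and $N(g)=g\bar g$ for $g\in A[i]$. The elements $N(g)$, that is the sums of two squares, are called \emph{norms}. In a field the nonzero norms form a group. We put
\[
H(a_1,\dots,a_r)=\langle a_1,a_1,\dots,a_r,a_r\rangle .
\]
Up to isometry, this quadratic form depends on the $a_j$ only modulo nonzero norms. We use Springer's theorem \cite[Chapter VII]{lam}: a quadratic form which is isotropic over an extension of odd degree is isotropic.

Let $\Sp=\P^1(\R)=\R\cup\{\infty\}$. For a variable $x$ put
\[
T_x=\R\Bigl[\frac1{1+x^2},\frac x{1+x^2}\Bigr],\qquad \zeta=\frac{x+i}{x-i}.
\]
Then $T_x[i]=\C[\zeta,\zeta^{-1}]$ and $\bar\zeta=\zeta^{-1}$, so $T_x$ is the ring of real trigonometric polynomials on $\Sp$.

A \emph{convex body} $C$ is a compact convex set with nonempty interior in a finite-dimensional real vector space. We denote by $\Na(C)$ the ring of germs along $C$ of Nash functions, that is, of real analytic algebraic functions \cite[Chapter 8]{bcr}. It is a domain, and its elements are determined by their values on $C$.

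We begin with three standard facts.

\begin{lem}\label{lem:special}
Let $(\OO,\mathfrak m)$ be a regular local $\R$-algebra and $\psi$ a diagonal quadratic form with coefficients in $\OO^\times$. Suppose that over $\Frac\OO$ the form $\psi$ is isotropic or represents some $c\in\mathfrak m\setminus\mathfrak m^2$. Then $\psi$ is isotropic over $\OO/\mathfrak m$.
\end{lem}
\begin{proof}
If $\OO$ is a discrete valuation ring and the reduction of $\psi$ is anisotropic, then $\psi$ takes nonzero values of even valuation at all nonzero vectors. This proves the lemma in dimension one. In general, apply this to $\OO_{(c)}$, with any $c\in\mathfrak m\setminus\mathfrak m^2$ in the isotropic case. Then use induction for the regular local ring $\OO/(c)$.
\end{proof}

\begin{lem}\label{lem:dense}
Let $W\to P$ be a continuous map of compact Hausdorff spaces with finite fibers. Let $\mathcal A$ be a $\C$-algebra of continuous functions on $W$ which separates points and whose closure contains the pullbacks of all continuous functions on $P$. Then $\mathcal A$ is dense in the algebra of continuous functions $W\to\C$.
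\end{lem}
\begin{proof}
Interpolate a given function on one fiber. The interpolant approximates it on all nearby fibers. Patch with a partition of unity on $P$.
\end{proof}

\begin{lem}\label{lem:FR}
Let $\nu\in T_x$ be positive on $\Sp$ and of degree at most $L$. There are $P,Q\in\C[\zeta]$ of degree at most $L$, whose coefficients are Nash functions of $\nu$, such that $N(P)=\nu$ and $Q\bar P+\bar QP=2$.
\end{lem}
\begin{proof}
By the Fej\'er--Riesz theorem there is a unique such $P$ with $P(0)>0$ and no zeros in the closed unit disc. Consider the differential $Q\mapsto Q\bar P+\bar QP$ on polynomials of degree at most $L$ with $Q(0)\in\R$. If $Q$ is in its kernel, then $Q/P$ is holomorphic on the disc and purely imaginary on the circle, so $Q=0$. Both spaces have dimension $2L+1$, so the differential is bijective. Now apply the inverse function theorem.
\end{proof}

For the rest of this section fix a convex body $C$, and put $R=\Na(C)$ and $B=R\otimes T_x$. Let $\Phi\in B[\sigma]$ be monic of degree $m$, and let
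\begin{equation}\label{eq:AW}
A=B[\sigma]/(\Phi),\qquad W=\{(c,x,\sigma)\in C\times\Sp\times\C:\Phi(c,x,\sigma)=0\}.
\end{equation}
Elements $g\in A[i]$ define functions on $W$, with $\bar g(w)=\overline{g(\bar w)}$. By Lemma \ref{lem:dense} they are dense among the continuous functions.

We call $u\in A$ a \emph{quotient of norms} if $uN(h)=N(g)$ for some $g,h\in A[i]$ without zeros on $W$. If two of $u$, $v$, $uv$ are quotients of norms, then so is the third.

\begin{prop}\label{prop:norm}
If $u\in A$ and $|u-1|<1$ on $W$, then $u$ is a quotient of norms.
\end{prop}
\begin{proof}
Let $D$ bound the trigonometric degrees of the coefficients of $\Phi$. Let $V[a,b]\subset A[i]$ be the free $R[i]$-module with basis
\[
\sigma^k\zeta^l,\qquad 0\le k<m,\quad a+kD\le l\le b-kD .
\]
Reduction modulo $\Phi$ shows that $V[a,b]V[a',b']\subset V[a+a',b+b']$. Conjugation maps $V[a,b]$ to $V[-b,-a]$.

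\emph{Step 1. For fixed $L\geq0$, if the coefficients of $e\in A\cap V[-L,L]$ are small enough on $C$, then $1+e$ is a quotient of norms.}

Put $E=2mD+1$ and $p=2+\zeta^E$. We solve
\[
N(p^2+g)=(1+e)(p\bar p+h)^2,\qquad g\in V[0,2E+L],\quad h\in A\cap V[-E,E].
\]
This is an equation in $A\cap V[-2E-L,2E+L]$, and it reads
\begin{equation}\label{eq:ift}
\Lambda(g,h)+N(g)-h^2-e(p\bar p+h)^2=0,\qquad \Lambda(g,h)=\bar p^2g+p^2\bar g-2p\bar ph .
\end{equation}
The linear map $\Lambda$ has constant coefficients and acts on the coefficient of each $\sigma^k$ separately. We claim that it is surjective.

Fix $k$, put $t=kD$, and let $\varphi$ be a real trigonometric polynomial of degree at most $2E+L-t$. We have $\bar p^2\zeta^l=4\zeta^l+4\zeta^{l-E}+\zeta^{l-2E}$. Using the monomials $\zeta^l$ with $l>2E-t$ in decreasing order, we reduce to $\deg\varphi\le2E-t$. Next, $1,\zeta^E,\zeta^{2E}$ are linear combinations of $p^2$, $\zeta^Ep\bar p$, $\zeta^{2E}\bar p^2$. Since $2E-2t\geq E$, the polynomial $\zeta^{2E-t}\varphi$ is a combination of these three with coefficients of degree at most $2E-2t$. Dividing by $\zeta^{2E-t}$ and averaging with the conjugate proves the claim.

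Choose a constant right inverse of $\Lambda$. Then \eqref{eq:ift} becomes a square polynomial system with coefficients in $R$, whose Jacobian at the zero solution for $e=0$ is the identity. By the implicit function theorem and compactness of $C$, for small $e$ it has a small solution with coefficients in $R$. As $|p|\geq1$ on $\Sp$, the elements $p^2+g$ and $p\bar p+h$ have no zeros on $W$.

\emph{Step 2.} For $\tau\in[0,1]$ let $u_\tau=1+\tau(u-1)$. Let $\nu_\tau\in B$ be the determinant of multiplication by $u_\tau$ on $A$. It has no zeros on $C\times\Sp$ and $\nu_0=1$, so it is positive. Lemma \ref{lem:FR} gives $P_\tau,Q_\tau$, and $Q_\tau\bar P_\tau=1+ij_\tau$ with $j_\tau\in B$. By Cayley--Hamilton, $u_\tau$ divides $\nu_\tau$ in $A[\tau]$. Hence
\[
1+j_\tau^2=N(Q_\tau)\nu_\tau=u_\tau r_\tau,\qquad r_\tau\in A .
\]
Here $j_\tau$ and $r_\tau$ have bounded degrees, and their coefficients are continuous on $C\times[0,1]$. Put $v=2+u_\tau r_{\tau'}+u_{\tau'}r_\tau-2j_\tau j_{\tau'}$. Then
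\[
u_\tau u_{\tau'}v=(u_\tau+u_{\tau'})^2+(u_\tau j_{\tau'}-u_{\tau'}j_\tau)^2 .
\]
We have $v=4$ for $\tau=\tau'$. By Step 1 there is $\delta>0$ such that $v$, and hence $u_\tau u_{\tau'}$, is a quotient of norms whenever $|\tau-\tau'|<\delta$. Finitely many steps lead from $u_0=1$ to $u_1=u$.
\end{proof}

Suppose now that for every $(c,x)$ the polynomial $\Phi$ has exactly one real root, and that this root is simple. Then $W$ is the disjoint union of three compact sets $W_0,W_+,W_-$, according to the sign of $\operatorname{Im}\sigma$.

\begin{cor}\label{cor:norm}
In this situation, every $u\in A$ which is positive on $W_0$ and has no zeros on $W_+$ is a quotient of norms.
\end{cor}
\begin{proof}
Choose $h\in A[i]$ close to $u^{-1/2}$ on $W_0$, to $u^{-1}$ on $W_+$ and to $1$ on $W_-$. Then $uN(h)$ is close to $1$ on $W$, and Proposition \ref{prop:norm} applies.
\end{proof}

\section{Positive polynomials on a simplex}\label{sec:simplex}

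Let $\Delta_r=\{a\in\R^r_{\geq0}:\sum a_j=1\}$, and put
\[
S_r=\R[a_1,\dots,a_r]/(\textstyle\sum a_j-1)\otimes T_y,\qquad S_r'=T_y+(1-x)S_r[x].
\]

\begin{thm}\label{thm:simplex}
\begin{enumerate}
\item[(a)] If $c\in S_r$ is positive on $\Delta_r\times\Sp$, then $H(a_1,\dots,a_r)$ represents $c$ over $\Frac S_r$.
\item[(b)] If $c\in S_r'$ is positive on $[0,1]\times\Delta_r\times\Sp$, then $H((1-x)a_1,\dots,(1-x)a_r,x)$ represents $c$ over $\Frac S_r[x]$.
\end{enumerate}
\end{thm}

We argue by induction on $r$, for families of polynomials $c$. The induction hypothesis gives representations which are Nash in $x$. Our task is to make them rational on a cover of odd degree.

\subsection{Extensions of odd degree}

The first lemma is a form of the Artin--Mazur description of Nash functions, cf.\ \cite[\S8.4]{bcr}.

\begin{lem}\label{lem:primitive}
Let $C'\subset V'$ be a convex body and let $F\subset\Frac\Na(C')$ be an extension of $\R(V')$ of finite degree $m$. For every $0<\eps<1/2$ we have $F=\R(V')(\eta)$ for some $\eta\in\Na(C')$ with the following properties. Its monic minimal polynomial $P$ lies in $\R[V'][Z]$. At each point of $C'$ we have $|\eta-1|<\eps$, and the other $m-1$ complex roots of $P$ have modulus less than $\eps$.
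\end{lem}
\begin{proof}
Let $E$ be the integral closure of $\R[V']$ in $F$. Rings of convergent power series are normal, so $E\subset\Na(C')$. This gives a section of the finite morphism $\Spec E\to V'$ over $C'$.

At a point of the section, Taylor expansion maps the completed local ring of $E$ onto that of $V'$. The former is a domain, because $E$ is a normal affine algebra, and the dimensions agree. So this map is an isomorphism, and $\Spec E\to V'$ is \'etale along the section. In particular, the section is open and closed in the set of complex points over $C'$.

By Lemma \ref{lem:dense}, after averaging with the conjugate, some $\eta\in E$ is $\eps$-close to the indicator function of the section. The characteristic polynomial of $\eta$ has a simple root, so it is the minimal polynomial.
\end{proof}

The next lemma is in the spirit of the Nash--Tognoli theorem \cite[\S14.1]{bcr}, and of Colliot-Th\'el\`ene's argument \cite{ct} that a smooth curve with a rational point has infinitely many points of odd degree. The rational point here is $\sigma=0$.

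Keep $C'$, $\eta$, $P$ as above, with $\eps$ small in terms of $m$. Let $C$, $R$, $B$ be as in Section \ref{sec:curves}.

\begin{lem}\label{lem:odd}
Let $\gamma=\gamma_0+\sigma\gamma_1$ with $\gamma_0\in R\otimes V'$ and $\gamma_1\in B\otimes V'$. Let $\sigma_1\colon\Sp\to(0,\infty)$ be smooth. Suppose that $\gamma(c,x,\sigma)$ lies in the interior of $C'$ whenever $c\in C$ and $0\le\sigma\le\sigma_1(x)$. Then there is a monic $\Phi\in B[\sigma]$ such that:
\begin{enumerate}
\item for every $(c,x)\in C\times\Sp$, it has exactly one real root $\rho(c,x)$, which is simple;
\item $\rho(c,0)=\sigma_1(0)$, and $\rho(c,\cdot)$ is as close to $\sigma_1$ in the $C^1$ norm as we wish, uniformly in $c$;
\item the field $F'=\Frac B[\rho]$ has odd degree over $\Frac B$ and contains $\eta(\gamma_0+\rho\gamma_1)$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\gamma_0$ does not depend on $x$, we have $\eta_0=\eta(\gamma_0)\in R$. Write
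\[
P(\gamma_0,Z)=(Z-\eta_0)P_1(Z),\qquad P_1\in R[Z].
\]
Choose $\delta>0$ such that $\gamma\in C'$ on $\Omega=\{(c,x,\sigma):-\delta\le\sigma\le\sigma_1(x)+\delta\}$. Let $\eta_1,\dots,\eta_m$ be the roots of $P(\gamma,Z)$, with $\eta_1=\eta(\gamma)$ on $\Omega$, and put $e_l=P_1(\eta_l)$.

As $\eps$ is small, on $\Omega$ we have $e_1>1/2$ and $|e_l|<1/4$ for $l\geq2$. The identity
\[
(\eta_l-\eta_0)e_l=P(\gamma_0,\eta_l)-P(\gamma,\eta_l)
\]
also gives $e_l=O(|\sigma|)$ for $l\geq2$, uniformly on $\Omega$. Hence we can fix $M$ with
\[
\sigma_1|e_l/e_1|^M\le|\sigma|/3\qquad\text{on }\Omega,\text{ for }l\geq2 .
\]
Then fix $J$ such that all $e_l^M(1+\sigma^2)^{-J}$ are bounded on $C\times\Sp\times\R$.

Let $0\le\chi(x,\sigma)\le1$ be a smooth function supported in $-\delta<\sigma<\sigma_1+\delta$ and equal to $1$ near $0\le\sigma\le\sigma_1$. The function $(1+\sigma^2)^J\chi\sigma_1e_1^{-M}$ is smooth on $C\times\Sp\times\Sp$. Approximate it in the $C^1$ norm by $\beta_1\in B\otimes T_\sigma$, and put $\beta=(1+\sigma^2)^{-J}\beta_1$. After multiplying $\beta_1$ by an element of $R$ close to $1$, we may assume that $\beta e_1^M=\sigma$ at $(x,\sigma)=(0,\sigma_1(0))$. Consider
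\[
\Theta=\prod_{l=1}^m(\sigma-\beta e_l^M)\in B[\sigma,(1+\sigma^2)^{-1}].
\]
If the approximation is good enough, the factors behave as follows for real $\sigma$.
\begin{itemize}
\item Outside $\Omega$ we have $|\beta e_l^M|<\delta\le|\sigma|$, so no factor vanishes.
\item On $\Omega$, the factors with $l\geq2$ have modulus between $|\sigma|/2$ and $3|\sigma|/2$.
\item On $\Omega$, the first factor is $C^1$-close to $\sigma-\chi\sigma_1$. So it has exactly one zero $\rho$, which is simple and satisfies (2).
\end{itemize}
Moreover $\Theta/\sigma^m\to1$ as $\sigma\to\infty$. Therefore $\Theta=\sigma^{m-1}(1+\sigma^2)^{-k}\Phi$ for some $k$, where $\Phi\in B[\sigma]$ is monic and satisfies (1).

The function $\rho$ is Nash near $C\times\Sp$, so $B[\rho]$ is a domain. The minimal polynomial of $\rho$ divides $\Phi$. At a general point $(c,x)$ it therefore has exactly one real root, which is simple. So its degree is odd.

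Finally, put $\sigma=\rho$ in $P(\gamma,Z)$ and in $\sigma-\beta P_1(Z)^M$. At each $(c,x)$ these two polynomials have only the root $\eta_1$ in common, and it is a simple root of the first. Their greatest common divisor in $F'[Z]$ is thus linear, with root $\eta(\gamma_0+\rho\gamma_1)$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{thm:simplex}]
Let $V$ be a finite-dimensional subspace of $S_r$, and let $C\subset V$ be a convex body consisting of elements as in (a). The identity map of $V$ is an element $c\in\Na(C)\otimes V$. Let $(\mathrm P_r)$ be the statement that, for all such $V$ and $C$, the form in (a) represents this $c$ over $\Frac(\Na(C)\otimes S_r)$. Define $(\mathrm P_r')$ from (b) in the same way.

These statements imply the theorem. Indeed, take for $V$ the line through the given polynomial, expand Nash functions in power series at that point, and apply Lemma \ref{lem:special}.

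Statement $(\mathrm P_1)$ follows from Lemma \ref{lem:FR}. The substitution $((1-x)a_1,\dots,(1-x)a_r,x)$ embeds $S_{r+1}$ in $S_r'$ with the same fraction field, so $(\mathrm P_r')$ implies $(\mathrm P_{r+1})$. It remains to deduce $(\mathrm P_r')$ from $(\mathrm P_r)$.

Given $C\subset V\subset S_r'$, let $R=\Na(C)$ and $B=R\otimes T_x$. Write $c=c_0+(1-x)w$, where $c_0=c|_{x=1}\in R\otimes T_y$. By Lemma \ref{lem:FR}, $c_0$ is a norm. For any $t$ we have
\begin{equation}\label{eq:split}
tc=(1-x)(c_0+tw)+xuc_0,\qquad u=1+\frac{t-1}x .
\end{equation}
We shall find $t$ in an extension of odd degree such that $t$ and $u$ are norms and $H(a_1,\dots,a_r)$ represents $c_0+tw$.

\emph{Step 1: a smooth choice.} Fix $D\geq1$ with $2D>\deg_xw$, and write $t=\sigma(1+x^2)^{-D}$. There is a smooth function $\sigma=\sigma_1(x)>0$ on $\Sp$ with $\sigma_1(0)=1$ such that
\begin{equation}\label{eq:conditions}
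u>0\ \text{ on }\Sp,\qquad c_0+tw>0\ \text{ on }\Delta_r\times\Sp\ \text{ for all }(c,x)\in C\times\Sp .
\end{equation}
Near $[0,1]$ take $t=1-x+\eps_1x$ with $\eps_1>0$ small. Then $u=\eps_1$ and $c_0+tw=c+\eps_1xw$. On $\Sp\setminus[0,1]$ take for $\sigma$ a small positive constant. The conditions are convex in $\sigma$, so a partition of unity gives $\sigma_1$.

\emph{Step 2: an algebraic choice.} Let $V'\subset S_r$ be a finite-dimensional space which contains $c_0$ and the $x$-coefficients of $w$ for all $c\in C$. Put $\gamma=c_0+\sigma(1+x^2)^{-D}w$. For $0\le\sigma\le\sigma_1$ its values form a compact set of positive elements of $V'$. They lie in the interior of a convex body $C'$ of positive elements.

Apply $(\mathrm P_r)$ to $C'$. The coefficients of the resulting representation generate a finite extension of $\R(V')$, to which we apply Lemmas \ref{lem:primitive} and \ref{lem:odd}. We obtain $\Phi$, $\rho>0$ and $F'$. Since $\rho(c,0)=1$ and $\rho$ is $C^1$-close to $\sigma_1$, the conditions \eqref{eq:conditions} still hold for $\sigma=\rho$.

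Substitution of $\gamma$ at $\sigma=\rho$ defines a homomorphism $\R[V'][\eta]\to F'$. It does not kill $\frac{\partial P}{\partial Z}(\eta)$. Hence the localization of $\R[V'][\eta]\otimes S_r$ at the kernel of the induced map to $F'\otimes S_r$ is regular. We apply Lemma \ref{lem:special} to $H(a_1,\dots,a_r)\perp\langle-c'\rangle$, where $c'$ is the identity map of $V'$. It follows that $H(a_1,\dots,a_r)$ represents $c_0+tw$ over $\Frac(F'\otimes S_r)$, with $t=\rho(1+x^2)^{-D}$.

\emph{Step 3: $t$ and $u$ are norms in $F'$.} Define $A$ and $W$ by \eqref{eq:AW}. The homomorphism $A\to F'$, $\sigma\mapsto\rho$, sends quotients of norms to nonzero norms. Corollary \ref{cor:norm} applies to $\sigma$, so $t$ is a norm.

Now regard $u$ as an element of $A\otimes_B\Frac B$. We have to remove its pole at $x=0$. The element $\kappa=\zeta+1=2x/(x-i)$ generates the ideal of $x=0$ in $B[i]$, and $\bar\kappa=\kappa/\zeta$. The product
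\[
\kappa u=\frac{2(x+t-1)}{x-i}
\]
lies in $A[i]$. It is congruent to $2i(\sigma-1)$ modulo $\kappa$, and it has no zeros on $W_+$.

Factor $\Phi(c,0,\sigma)=(\sigma-1)\Psi\bar\Psi$, where the monic polynomial $\Psi$ has all its roots in the upper half-plane. The three factors are coprime for each $c$, so $\Psi\in R[i][\sigma]$. Thus
\[
(\sigma-1)\Psi\bar\Psi\in\kappa A[i].
\]
This has two consequences. First, $uN(h)\in A$ for every $h=\Psi+\kappa h_1$ with $h_1\in A[i]$. Second, $\Psi/\kappa$ extends continuously to $W_+$, because $(\sigma-1)\bar\Psi$ has no zeros there.

Choose $h_1$ close to $1-\Psi/\kappa$ on $W_+$ and close to $0$ on $W_0\cup W_-$. Then $h$ has no zeros on $W_0\cup W_-$, so $\bar h$ has none on $W_+$. Hence $uN(h)=(\kappa u)(h/\kappa)\bar h$ has no zeros on $W_+$, and it is positive on $W_0$. By Corollary \ref{cor:norm}, $u$ is a norm in $F'$.

By \eqref{eq:split}, the form in (b) represents $c$ over $\Frac(F'\otimes S_r)$. This field has odd degree over $\Frac(R\otimes S_r[x])$, and Springer's theorem gives $(\mathrm P_r')$.
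\end{proof}

\begin{cor}\label{cor:isotropy}
Let $S_r\to K$ be an $\R$-homomorphism to a field, under which all $a_j$ have nonzero images. Let $A\subset K$ be a finite $S_r$-algebra, and let $M$ be the set of complex points of $\Spec A$ over $\Delta_r\times\Sp$.
\begin{enumerate}
\item[(a)] If $M=\emptyset$, then $H(a_1,\dots,a_r)$ is isotropic over $K$.
\item[(b)] If $0\neq v\in A$ takes no value in $(-\infty,0]$ on $M$, then $H(a_1,\dots,a_r,-v)$ is isotropic over $K$.
\end{enumerate}
\end{cor}
\begin{proof}
We start with (b). The case $v=1$ is clear. Otherwise map $x$ to $v/(v-1)$, so that $x/(1-x)=-v$. Let $\mathfrak p$ be the kernel of $S_r[x]\to K$. Since $(1-x)^{-1}=1-v$ is integral over $S_r$, there is $P_0\in\mathfrak p$ with $P_0\equiv1$ modulo $1-x$.

The ideal $\mathfrak p$ has no zero on $[0,1]\times\Delta_r\times\Sp$. Such a zero would have $x\neq1$, and by lying over it would give a point of $M$ with $v\le0$.

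Let $P_1,\dots,P_k$ generate $\mathfrak p$, with $P_1\notin\mathfrak p^2S_r[x]_{\mathfrak p}$. For small $\eps>0$ the polynomial
\[
c=P_0^2+(1-x)^2(P_1^2+\dots+P_k^2)+\eps(1-x)P_1
\]
satisfies the hypothesis of Theorem \ref{thm:simplex}(b), and it has order one at $\mathfrak p$. Lemma \ref{lem:special} gives the claim.

For (a), argue in the same way with the kernel of $S_r\to K$, the polynomial $c=\sum P_l^2+\eps P_1$, and Theorem \ref{thm:simplex}(a).
\end{proof}

\section{Pythagoras numbers of function fields}\label{sec:fields}

\subsection{Rotations}

Let $n\geq2$. For a vector $g$ with $2n$ coordinates put
\[
z_j=g_{2j-1}+ig_{2j},\quad w_j=g_{2j-1}-ig_{2j},\quad q_j(g)=z_jw_j,\quad q(g)=\sum_{j=1}^nq_j(g).
\]
On $\C^{2n}$ we use the $O_{2n}(\R)$-invariant norm $\|g\|^2=\|z\|^2+\|w\|^2$. We embed $\P^{2n-1}(\C)$ in a Euclidean space by sending a line to the orthogonal projector onto it. Dimensions of semialgebraic sets are real dimensions. Define
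\[
\mu(g)=\max_j\min(|z_j|,|w_j|)/\|g\|,\qquad \theta(g)=|q(g)|/\|g\|^2 .
\]

\begin{lem}\label{lem:position}
There is $c_n>0$ with the following property. Let $S\subset\P^{2n-1}(\C)$ be a compact semialgebraic set of dimension at most $2n-3$. Suppose that its intersection with every affine subspace has at most $b\geq1$ connected components. Then there is $k\in O_{2n}(\R)$ with $\mu\geq c_n/b$ on $kS$.
\end{lem}
\begin{proof}
We first recall the covering estimate of Vitushkin and Ivanov, see \cite{yc}. Take a cubical grid of side $\delta\le1$, translated so that its planes of codimension greater than $2n-3$ miss $S$. If a closed cube meets $S$, take a face of minimal dimension that meets $S$. Its relative boundary misses $S$, so it contains a whole component of the intersection of $S$ with its affine span. There are $O(\delta^{-(2n-3)})$ such spans. Hence $S$ is covered by $O(b\delta^{-(2n-3)})$ cubes.

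The zero set $Z$ of $\mu$ is a union of $2^n$ linear spaces $\P^{n-1}(\C)$, and the distance to $Z$ is $O(\mu)$. The set $Z$ has codimension $2n-2$ in the quadric $Q=\{q=0\}$, on which $O_{2n}(\R)$ acts transitively. Therefore, for any point $g$, the set of $k$ with $kg$ within distance $O(\delta)$ of $Z$ has Haar measure $O(\delta^{2n-2})$. Indeed, if this set is nonempty, we may replace $g$ by a point of $Q$ at distance $O(\delta)$.

So the set of $k$ with $\mu<\delta$ somewhere on $kS$ has measure $O(b\delta)$. This is less than $1$ for $\delta=c_n/b$ with $c_n$ small.
\end{proof}

The next proposition combines this polynomial loss with an exponential gain. A similar use of quantitative general position occurs in Donaldson's work \cite{donaldson}.

\begin{prop}\label{prop:rotation}
Let $Y\subset\P^{2n-1}(\C)\times\P^1(\C)^L$ be a compact semialgebraic set of dimension at most $2n-3$, disjoint from $\P^{2n-1}(\C)\times\Sp^L$. There is a matrix $G\in O_{2n}(T_{x_1}\otimes\dots\otimes T_{x_L})$ such that the rational map $(g,x)\mapsto g'=G(x)g\in\P^{2n-1}$ is regular at all points of $Y$, and
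\begin{equation}\label{eq:avoid}
|q(g')|<\max_j|q_j(g')|\qquad\text{on }Y .
\end{equation}
\end{prop}
\begin{proof}
Let $\zeta_l=(x_l+i)/(x_l-i)$, and let $m\geq2$ be an integer. The formula
\[
\Gamma_l(z,w)=(\zeta_l^mz,\zeta_l^{-m}w)
\]
defines an element $\Gamma_l\in O_{2n}(T_{x_l})$. The induced map $\P^{2n-1}\times\P^1\dashrightarrow\P^{2n-1}$ is regular wherever $z\neq0$ and $w\neq0$, even if $x_l=\pm i$.

We choose $k_0,\dots,k_L\in O_{2n}(\R)$ successively, and put $g^{(0)}=k_0g$ and $g^{(l)}=k_l\Gamma_lg^{(l-1)}$. We claim that one can achieve
\begin{equation}\label{eq:mu}
\mu(g^{(l)})\geq m^{-\nu}\qquad\text{on }Y,
\end{equation}
with $\nu$ independent of $m$. For $l=0$ this follows from Lemma \ref{lem:position}.

Suppose that it holds for $l-1$. Then $\Gamma_lg^{(l-1)}$ is given by multihomogeneous polynomials of degree $O(m)$ without common zeros on $Y$. Lift $Y$ to a product of unit spheres. In this fixed semialgebraic set, the preimage of an affine subspace is the zero set of a polynomial of degree $O(m)$. By the Milnor--Thom bound \cite[\S11.5]{bcr} it has at most $m^{O(1)}$ connected components, and so has its image. Lemma \ref{lem:position} now provides $k_l$.

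Put $\lambda_l=\max(|\zeta_l|,|\zeta_l|^{-1})\in[1,\infty]$. The map $\Gamma_l$ preserves $q$, and always $\|z\|,\|w\|\geq\mu(g)\|g\|$. Hence \eqref{eq:mu} gives
\[
\theta(g^{(l)})\le m^{2\nu}\lambda_l^{-2m}\theta(g^{(l-1)}).
\]
By compactness there is $\lambda>1$ with $\max_l\lambda_l\geq\lambda$ on $Y$. For $g'=g^{(L)}$ and large $m$ we get
\[
\theta(g')\le m^{2\nu L}\lambda^{-2m}<m^{-2\nu}\le\mu(g')^2\le\max_j|q_j(g')|/\|g'\|^2 .
\]
So $G=k_L\Gamma_L\cdots k_1\Gamma_1k_0$ has the required properties.
\end{proof}

\subsection{Main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f=f_1^2+\dots+f_e^2\neq0$ with $e>2n$. We may assume that $K$ is finitely generated. The case $n=1$ is contained in Pfister's theorem. If $-1$ is a square, then every element is a sum of two squares. So let $n\geq2$ and $\sqrt{-1}\notin K$. Models of $K$ will be smooth and projective over $\R$. They are geometrically irreducible.

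\emph{Step 1. There are $g\in K^{2n}$ with $q(g)\neq0$ and a model $X$ such that $[g]\colon X\to\P^{2n-1}$ and $u=f/q(g)\colon X\to\P^1$ are morphisms, and $0<u<\infty$ on $X(\R)$.}

If $K$ is formally real, take a model on which $[f_1:\dots:f_e]$ is a morphism. The image of its real points has dimension at most $n$, so it misses the center of a general real linear projection to $\P^{2n-1}$. Let $g$ be the image of $(f_1,\dots,f_e)$, and blow up further. If $u$ is constant, we are done.

If $K$ is not formally real, models have no real points. We then take $g=(t,0,\dots,0)$ with $f/t^2$ nonconstant. So in both cases we may assume that $u$ is nonconstant.

\emph{Step 2: general pencils.} Embed $X$ in a real projective space and let $L=2n$. Take real linear forms $\ell_l,\ell_l'$, put $x_l=\ell_l/\ell_l'$ for $1\le l\le L$, and let
\[
\widehat X=\{(p,x)\in X(\C)\times\P^1(\C)^L:\ell_l(p)=x_l\ell_l'(p)\text{ for all }l\},
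\]
where the equations are read homogeneously in $x_l$.

If $p$ is not real, then the values of real linear forms at a lift of $p$ fill $\C$. So the condition $(p,x)\in\widehat X$ imposes $2L$ independent real linear conditions on the forms. Consequently, if $E$ is a semialgebraic subset of $(X(\C)\setminus X(\R))\times\P^1(\C)^L$, then $\dim(E\cap\widehat X)\le\dim E-2L$ for general forms. We apply this to
\begin{align*}
E_1&=\{u(p)\in[-\infty,0],\ x_1,x_2\in\Sp\},\\
E_2&=\{u(p)\in\{0,\infty\},\ x_1\in\Sp\},\\
E_3&=\{u(p)\in[-\infty,0],\ x\in\Sp^L\}.
\end{align*}
We obtain $\dim((E_1\cup E_2)\cap\widehat X)\le2n-3$ and $E_3\cap\widehat X=\emptyset$. Hence Proposition \ref{prop:rotation} applies to the image $Y$ of $(E_1\cup E_2)\cap\widehat X$ under $[g]\times\mathrm{id}$.

Let $g'=G(x_1,\dots,x_L)g\in K^{2n}$. The condition \eqref{eq:avoid} is open, so after a small constant rotation we may assume that no coordinate of $g'$ is zero. Then the elements $a_j=q_j(g')/q(g)$ are nonzero, and their sum is $1$.

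\emph{Step 3: the preimage of the simplex.} Let $\widetilde X\to X$ be a model on which all $x_l$ and $[a_1:\dots:a_n]$ are morphisms. Consider
\[
\pi=([a_1:\dots:a_n],x_1)\colon\widetilde X\to\P^{n-1}\times\P^1 .
\]
We regard $U=\Spec S_n$ as an open subset of the target, and put $\widetilde M=\pi^{-1}(\Delta_n\times\Sp)\subset\widetilde X(\C)$.

On the simplex we have $|\sum a_j|\geq\max|a_j|$. By \eqref{eq:avoid}, no point of $\widetilde M$ maps to $E_1\cup E_2$. Thus
\begin{equation}\label{eq:M}
u\notin\{0,\infty\}\text{ on }\widetilde M,\quad\text{and}\quad x_2\notin\Sp\text{ at all points of }\widetilde M\text{ where }u<0 .
\end{equation}
The ring $A=\Gamma(\pi^{-1}(U),\OO)\subset K$ is finite over $S_n$. Let $M$ be as in Corollary \ref{cor:isotropy}. By Stein factorization, $\widetilde M\to M$ is surjective with connected fibers.

Suppose first that $M=\emptyset$. Then $H(a_1,\dots,a_n)$ is isotropic. It is similar to the sum of $2n$ squares, which is therefore isotropic and represents $f$. From now on let $M\neq\emptyset$.

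\emph{Step 4: $u$ is approximately a norm on $M$.} The image under $\pi$ of the poles of $u$ is closed and misses $\Delta_n\times\Sp$. So there is $b\in S_n$, positive on $\Delta_n\times\Sp$, with $u_1=b^2u\in A$.

Let $M_\pm\subset M$ be the images of the sets $\{u<0,\ \pm\operatorname{Im}x_2>0\}\subset\widetilde M$. By \eqref{eq:M} and connectedness of the fibers, they are compact and disjoint, and their union is $\{u_1<0\}$. They are exchanged by conjugation. Choose a continuous $\beta\colon M\to[0,1]$ with $\beta(\bar p)=1-\beta(p)$ and $\beta=1$ near $M_+$.

Define $h_0=u_1^{-\beta}$ using the principal branch. It equals $u_1^{-1}$ near $M_+$ and $1$ near $M_-$, so it is continuous on $M$. It satisfies
\[
h_0(p)\overline{h_0(\bar p)}=u_1(p)^{-1}.
\]
By Lemma \ref{lem:dense} there is $h\in A[i]$ such that $v=u_1N(h)$ is close to $1$ on $M$. By Corollary \ref{cor:isotropy}(b), the form $H(a_1,\dots,a_n,-v)$ is isotropic over $K$.

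Multiply this form by $q(g)$. Each $q(g)a_j$ is a nonzero norm, and $q(g)v=fb^2N(h)$. So $H(1,\dots,1,-f)$ is isotropic:
\[
N(y_1)+\dots+N(y_n)=fN(y_0),\qquad 0\neq(y_0,\dots,y_n)\in K(i)^{n+1}.
\]
If $y_0\neq0$, then $f=\sum_jN(y_j/y_0)$. If $y_0=0$, then the sum of $2n$ squares is isotropic and again represents $f$.
\end{proof}

The lower bound in Corollary \ref{cor:asymptotic} comes from the following parity argument.

\begin{prop}\label{prop:lower}
Let $m\geq1$, let $k\supset\R$ be a formally real field, and let $c_0,\dots,c_m\in k^\times$ be sums of squares. Suppose that $\langle c_0,\dots,c_m,-1\rangle$ is anisotropic over $k(i)$. Then $f=c_0+c_1x_1^2+\dots+c_mx_m^2$ is not a sum of $2m+1$ squares in $k(x_1,\dots,x_m)$.
\end{prop}
\begin{proof}
Suppose that $f=g_0^2+\dots+g_{2m}^2$. Let $X\to\P^m_k$ be a smooth projective model on which $\phi=[g_0:\dots:g_{2m}]$ is a morphism. With $x_0=1$, the divisors
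\[
D=-\min_l\operatorname{div}(x_l),\qquad D'=-\min_l\operatorname{div}(g_l)
\]
represent the pullbacks of the hyperplane classes of $\P^m$ and $\P^{2m}$.

Along a prime divisor with formally real function field, both $2D$ and $2D'$ agree with $-\operatorname{div}(f)$. On a resolution of any other prime divisor, all closed points have even degree, since extensions of $k$ of odd degree are formally real. Hence $(D')^m\equiv D^m=1$ modulo $2$.

Let $\Lambda\subset\P^{2m}$ be given by $y_{2l-1}+iy_{2l}=0$ for $1\le l\le m$. On $\Lambda$ the form $\sum y_l^2$ is the square of a linear form. The group $SO_{2m+1}$ has two orbits in $\P^{2m}$, namely the quadric and its complement, and $\Lambda$ meets each in codimension $m$. By Kleiman's transversality theorem \cite{kleiman}, the preimage of a general translate of $\Lambda$ is a finite subscheme of $X_{k(i)}$ on which all $x_l$ and $g_l$ are regular.

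This subscheme has odd degree $(D')^m$, so it contains a point of odd degree. At that point $f$ is a square. This contradicts Springer's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:asymptotic}]
The upper bound is Theorem \ref{thm:main}, and the lower bound for $n=2$ is \cite{cep}. For $n\geq3$ put $j=\lceil\log_2n\rceil$ and $m=n-j\le2^j-2$. Let $k=\R(t_1,\dots,t_j)$, and let $c_0,\dots,c_m$ be the products of the elements $1+t_l^2$ over $m+1$ distinct nonempty sets of indices.

Over $k(i)$, the form $\langle c_0,\dots,c_m,-1\rangle$ is a subform of $\bigotimes_l\langle1,1+t_l^2\rangle$. The latter is anisotropic, because the $1+t_l^2$ are local coordinates at $(i,\dots,i)$. Proposition \ref{prop:lower} gives a sum of squares in $n$ variables that needs at least $2m+2$ squares.
\end{proof}

\subsection{Levels and higher powers}

Levels of fields are powers of two \cite[Chapter XI]{lam}. Theorem \ref{thm:main} therefore gives the following.

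\begin{cor}
If $K$ is not formally real and has transcendence degree $n\geq1$ over $\R$, then its level is at most $2^{1+\lfloor\log_2n\rfloor}$.
\end{cor}

Becker's method \cite{becker}, which rests on Hilbert's identities, now yields a bound for even powers that is polynomial in $n$. Compare \cite[Lemma 2.2]{ko}.

\begin{cor}\label{cor:higher}
If $K$ has transcendence degree $n\geq1$ over $\R$, then
\[
p_{2s}(K)\le(n+1)\binom{2n+2s+1}{2s}.
\]
\end{cor}
\begin{proof}
The $s$-th power of the Euclidean form is a multiple of the average of $2s$-th powers of linear forms over the sphere. So it is an interior point of the cone they generate, cf.\ \cite{reznick}. Hence for small $\eps>0$ the form
\[
\Psi=2^{-s}(Y^2+Y_0^2+\dots+Y_{2n}^2)^s+\eps Y^{2s-1}Y_0
\]
lies in this cone. By Carath\'eodory's theorem it needs at most $\binom{2n+2s+1}{2s}$ summands.

We may assume that $K$ is finitely generated. Let $f=\sum f_l^{2s}\neq0$. As in Step 1 of the proof of Theorem \ref{thm:main}, there are a model $X$ and linear combinations $g_0,\dots,g_n$ of the $f_l$ such that $u=f/\sum g_j^{2s}$ is regular and positive on $X(\R)$. By Stone--Weierstrass, $u=w^{2s}(1+\eps y_0)$ with $w,y_0\in K$ and $|y_0|<1$ on $X(\R)$. By Artin's theorem and Theorem \ref{thm:main}, $1-y_0^2=y_1^2+\dots+y_{2n}^2$. Thus $f=w^{2s}\Psi(1,y_0,\dots,y_{2n})\sum g_j^{2s}$.
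\end{proof}

\section{Open problems}

The first question concerns the ground field.

\begin{question}
Does Theorem \ref{thm:main} hold over every real closed field?
\end{question}

For rational function fields, the Tarski principle shows what is at stake. One needs representations by $2n$ squares whose degrees are bounded in terms of $n$ and the degree of the polynomial. Our degrees also depend on its coefficients.

\begin{question}
Does Theorem \ref{thm:simplex}(a) hold without denominators?
\end{question}

The bound in Corollary \ref{cor:higher} was not optimized, and it leaves the following problem.

\begin{question}
For fixed $s\geq2$, what is the precise asymptotic behavior of $p_{2s}(\R(x_1,\dots,x_n))$ as $n\to\infty$?
\end{question}

\end{document}
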